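\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[british]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}

\title{On the Choquet--Deny property of connected groups}
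\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A locally compact group is Choquet--Deny if no adapted random walk on it has a non-constant bounded continuous harmonic function. We prove that a connected group is Choquet--Deny if and only if each of its commutators has a relatively compact conjugacy class. In particular, simply connected nilpotent Lie groups of step at least $3$ are not Choquet--Deny. This answers a question left open by work of Guivarc'h from 1973. On these groups we also locate the critical moment: a finite logarithmic moment forces bounded harmonic functions to be constant, and no smaller power of the logarithm does, even for symmetric walks.
\end{abstract}

\smallskip\noindent
{\em Keywords:} Random walk; harmonic function; Choquet--Deny theorem; nilpotent Lie group; centre of mass; small-ball estimate.

\smallskip\noindent
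{\em Mathematics Subject Classifications:} 60B15 (Primary) 60J50, 43A05, 22E25 (Secondary).

\section{Introduction and main results}

Let $G$ be a locally compact group with identity $e$, and let $X,X_1,X_2,\ldots$ be independent elements of $G$ with a common Radon law $\mu$. The associated random walk is $S_0:=e$, $S_n:=X_1\cdots X_n$. A bounded continuous function $h$ on $G$ is \emph{harmonic} if
\[ h(x)=\E\, h(xX) \quad\text{for all } x\in G. \]
We call $\mu$ \emph{adapted} if its support generates a dense subgroup, and we call $G$ \emph{Choquet--Deny} if all harmonic functions are constant for every adapted $\mu$.

Abelian groups are Choquet--Deny \cite{CD}, and so are finitely generated nilpotent groups \cite{DM}. Guivarc'h \cite{Gu} reached the same conclusion on locally compact nilpotent groups when $\mu$ has a finite moment of some positive order. Whether the moment assumption can be dropped has been an open problem since then: see \cite{Jo}, \cite{JR} and \cite[\S1.3]{BB}. We show that it cannot, and we determine which connected groups have the property.

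Write $[x,y]:=xyx^{-1}y^{-1}$. The deciding condition is the following.
\begin{description}
\item[(B)] For all $x,y\in G$, the set $\{g[x,y]g^{-1}:g\in G\}$ is relatively compact.
\end{description}

\begin{theorem}\label{thm:main}
A connected locally compact group $G$ is Choquet--Deny if and only if \textup{(B)} holds. When \textup{(B)} fails, some $\mu$ with $\supp\mu=G$ has a non-constant harmonic function.
\end{theorem}

We identify a simply connected nilpotent Lie group with its Lie algebra by the exponential map, and write $|\cdot|$ for the maximum norm in a fixed basis. If $u$ is not central, then $g\mapsto gug^{-1}$ is a non-constant polynomial map and so is unbounded. Hence (B) says that all commutators are central.

\begin{corollary}\label{cor:nil}
A simply connected nilpotent Lie group is Choquet--Deny if and only if its step is at most $2$.
\end{corollary}

Our second theorem says how heavy the tails of a counterexample must be.

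\begin{theorem}\label{thm:moment}
Let $G$ be a simply connected nilpotent Lie group of step $\kappa$.
\begin{itemize}
\item[(i)] If $\mu$ is adapted and $\E\log(1+|X|)<\infty$, then all harmonic functions are constant.
\item[(ii)] If $\kappa\ge3$, there is a symmetric $\mu$ with $\supp\mu=G$ that has a non-constant harmonic function and satisfies $\E[(\log(1+|X|))^\gamma]<\infty$ for all $\gamma\in(0,1)$.
\end{itemize}
\end{theorem}

\begin{remarks}
(i) The case of step $2$ in Corollary~\ref{cor:nil} is known \cite{Gu,Jo}. Raugi \cite{Ra} stated the Choquet--Deny theorem for all second countable locally compact nilpotent groups. B\'enard and Breuillard \cite[\S1.3]{BB} record the problem as open in spite of that paper. Corollary~\ref{cor:nil} shows that the statement is false.

(ii) For \emph{spread-out} laws, meaning that some convolution power is not singular, the property holds on a connected group exactly when the group has polynomial growth: see \cite{Az,Gu} and the survey in \cite{JR}. Theorem~\ref{thm:main} shows that the answer for arbitrary laws is much more restrictive. To our knowledge the weakest moment assumption known before Theorem~\ref{thm:moment}(i) was that of \cite{Gu}.

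(iii) Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV} proved that a countable group is Choquet--Deny if and only if it has no non-trivial quotient in which all non-identity conjugacy classes are infinite. Theorem~\ref{thm:main} is a counterpart for connected groups. The two criteria differ already for nilpotent groups. We do not obtain a classification of all locally compact groups.
\end{remarks}

Our construction has a parallel in the work of Lo and Wade \cite{LW} on the centre of mass of a random walk. The centre of mass weights each increment by the time at which it occurs, so it depends on the order of the increments and is spread over more values than the walk is. Lo and Wade turn this into a small-ball estimate, sum the estimate over a sparse sequence of times, and control the motion between those times, to prove transience. In a group of step $3$ the second layer of coordinates is such a weighted sum, and a large jump magnifies it into the third layer (Example~\ref{ex:engel}). We consider the ratio of two trajectories and show that it avoids an annulus around $e$. For this we use small-ball estimates for words in independent variables.

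From \cite{FHTV} we borrow the idea of placing ever larger jumps at the record times of a heavy-tailed sequence, so that a trajectory can be read backwards from its endpoint. On a nilpotent group this cannot work with a purely atomic law, because repeated increments satisfy identities. We therefore split every atom again at each scale, fast enough that repetitions do not occur.

Section~\ref{sec:ex} contains examples, and Section~\ref{sec:gap} gives a criterion for the existence of a non-constant harmonic function. The two directions of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:neg} and~\ref{sec:pos}, and Theorem~\ref{thm:moment} in Section~\ref{sec:nil}. Auxiliary facts on analytic and polynomial maps are in Appendix~\ref{sec:app}.

\section{Examples}\label{sec:ex}

\begin{example}[The Engel group]\label{ex:engel}
Let $G=\R^3\rtimes\R$, with $(v,t)(v',t')=(v+A_tv',t+t')$ and
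\[ A_t(v_1,v_2,v_3)=(v_1,\ v_2+tv_1,\ v_3+tv_2+\tfrac12t^2v_1). \]
This group has step $3$, so it is not Choquet--Deny. For increments $((\xi_i,0,0),t_i)$, with $T_i:=t_1+\cdots+t_i$, we have
\[ S_n=\Big(\Big(\sum_{i\le n}\xi_i,\ \sum_{i\le n}T_{i-1}\xi_i,\ \frac12\sum_{i\le n}T_{i-1}^2\xi_i\Big),T_n\Big). \]
When every $t_i$ is $1$, the second coordinate is $n$ times the difference between the walk $\sum_{i\le n}\xi_i$ and its centre of mass.

Let $S_n'$ be the product of the same increments in another order. Then $S_nS_n'^{-1}=((0,\Delta,\zeta),0)$ for some $\zeta$, where $\Delta$ is the difference of the two weighted sums. For generic increments $\Delta\ne0$. If both products are preceded by the jump $(0,R)$, the ratio becomes $((0,\Delta,\zeta+R\Delta),0)$. Thus a large enough jump drives all rearrangements of the later increments far apart.
\end{example}

\begin{example}[Compact centre]
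Divide the Engel group by the central subgroup $\{((0,0,j),0):j\in\Z\}$. Conjugating a commutator changes only $v_3$, which now lies in a circle. So (B) holds, and this group of step $3$ is Choquet--Deny.
\end{example}

\begin{example}[Euclidean motions]
In $\R^d\rtimes \mathrm{SO}(d)$ the elements with relatively compact conjugacy class are the translations. Hence this group is Choquet--Deny if and only if $d\le2$.
\end{example}

\section{Trajectories that stay apart}\label{sec:gap}

In this section $G$ is a non-compact connected Lie group, with a compatible metric $\rho$ whose closed balls are compact. We put $|x|:=\rho(e,x)$ and assume that $|x^{-1}|=|x|$.

\begin{lemma}\label{lem:gap}
Suppose that there are a set $A\subseteq G$ and an event $\cG$ with $\Pr(\cG)\ge3/4$ such that $S_n\in A$ for all $n$ on $\cG$, and
\begin{equation}\label{eq:gap}
|aa'^{-1}|\notin(\tfrac14,1]\quad\text{for all }a,a'\in A.
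\end{equation}
Then there is a non-constant harmonic function.
\end{lemma}

\begin{proof}
Choose $z$ with $|z|=1/2$. Choose a continuous $\varphi:G\to[0,1]$ with $\varphi(e)=1$ and with compact support so small that $z^{-1}\supp\varphi\subseteq\{x:\frac14<|x|<1\}$. Set $f(x):=\sup_{a\in A}\varphi(xa^{-1})$. Then $f=1$ on $A$, and $f=0$ on $zA$ by \eqref{eq:gap}. Also
\[ \sup_x|f(ux)-f(x)|\le\sup_y|\varphi(uy)-\varphi(y)|\to0\quad\text{as }u\to e. \]
So the functions $h_n(x):=n^{-1}\sum_{j<n}\E f(xS_j)$ are equicontinuous, and a subsequence converges pointwise to a continuous $h$. Since $|\E h_n(xX)-h_n(x)|\le1/n$, the limit is harmonic. Finally $h(e)\ge3/4$ and $h(z)\le1/4$.
\end{proof}

We next describe a family of laws. Fix an integer $k_0\ge3$ and a non-decreasing sequence of positive integers $(N_k)_{k\ge k_0}$, and put $b_k:=k^2N_k^2$. A \emph{letter} consists of the following independent random variables:
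\begin{itemize}
\item a \emph{level} $\ell$, which takes each integer value $k\ge k_0$ with positive probability;
\item \emph{digits} $i_k$, uniform on $\{1,\ldots,b_k\}$, for $k\ge k_0$;
\item a \emph{sign} $\sigma$, which is either always $1$ or uniform on $\{-1,1\}$.
\end{itemize}
For $k\ge\ell$ the \emph{$k$-label} of the letter is $(\ell;i_\ell,\ldots,i_k)$. If $\ell<k$, the \emph{parent} of this label is $(\ell;i_\ell,\ldots,i_{k-1})$. The $k$-label $(k;1)$ is called \emph{spare}.

To each $k$-label we shall assign a closed ball of radius $\delta_k$, its \emph{cell}, where $\delta_k\to0$. Each cell is to lie in the cell of its parent. The cell of the spare $k$-label is centred at $d_k$, where $(d_k)$ is a fixed sequence with $|d_k|\le k$ whose tails are all dense in $G$. The cells of a letter shrink to a point $\xi$, and we set $X:=\xi^\sigma$. The spare cells ensure that $\supp\mu=G$. If the sign is uniform, $\mu$ is symmetric.

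Let $X_1,X_2,\ldots$ come from independent letters. Let $\cG$ be an event on which the following hold for all $k\ge k_0$.
\begin{description}
\item[(G1)] At least one of the first $N_k$ letters has level greater than $k$.
\item[(G2)] The digits $i_k$ of the first $N_k$ letters are distinct, and none equals $1$.
\end{description}
For a given $k$, (G2) fails with probability at most $N_k^2/b_k=k^{-2}$.

Take an outcome in $\cG$ and $n\ge1$. Let $k$ be the largest level among the first $n$ letters, and let $j$ be the first index with that level. The word formed by the signed $k$-labels of letters $j,\ldots,n$ is called a \emph{$k$-block}. By (G1) and (G2), it consists of fewer than $N_k$ distinct labels, it starts with a label of level $k$, and it omits the spare $k$-label.

Let $\cW_k$ be the finite set of all $k$-blocks that can occur, together with the empty word. For $s\in\cW_k$, let $\langle s\rangle$ be the set of products obtained by replacing each label by a point of its cell, raised to its sign. The empty word gives $\{e\}$. Let $K_k$ be the compact set of products of fewer than $N_k$ factors, each a point of the cell of a $(k-1)$-label or the inverse of such a point. The empty product is included, and $K_{k_0}=\{e\}$.

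We require the following for all $s,s'\in\cW_k$, $x\in\langle s\rangle$, $x'\in\langle s'\rangle$ and $p,p'\in K_k$.
\begin{description}
\item[(S1)] If $s\ne s'$, then $|pxx'^{-1}p'^{-1}|>2$.
\item[(S2)] If $s=s'$, then $\rho(pxx'^{-1}p'^{-1},pp'^{-1})\le2^{-k}$.
\end{description}

\begin{proposition}\label{prop:decode}
If $\Pr(\cG)\ge3/4$ and \textup{(S1)} and \textup{(S2)} hold for all $k\ge k_0$, then there is a non-constant harmonic function.
\end{proposition}

\begin{proof}
Let $A$ be the set of all values of $S_n$, $n\ge0$, for outcomes in $\cG$. We check \eqref{eq:gap}. Let $a$ and $a'$ be the products of two initial segments of such outcomes, not both empty, and suppose that $|aa'^{-1}|\le2$.

Let $k$ be the largest level occurring in either segment, and cut each segment just before its first letter of level $k$. This gives $a=px$ and $a'=p'x'$, with $x\in\langle s\rangle$ and $x'\in\langle s'\rangle$ for some $s,s'\in\cW_k$. The word is empty if the segment has no letter of level $k$. By (G1) we have $p,p'\in K_k$. Now (S1) forces $s=s'$, and then (S2) gives
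\[ \big||aa'^{-1}|-|pp'^{-1}|\big|\le2^{-k}. \]
Here $p$ and $p'$ are products of initial segments in which all levels are less than $k$.

Start with $|aa'^{-1}|\le1$ and repeat this step. The values of $k$ strictly decrease, so the accumulated change is at most $2^{1-k_0}\le1/4$, and the bound $2$ is never exceeded. The procedure ends with two empty segments, whose ratio is $e$. Hence $|aa'^{-1}|\le1/4$, and Lemma~\ref{lem:gap} applies.
\end{proof}

\section{Unbounded commutators}\label{sec:neg}

Let $G$ be a connected Lie group that violates (B), with a left-invariant Riemannian metric. Fix a commutator $c$ and a sequence $(g_i)$ such that $|g_icg_i^{-1}|\to\infty$. Necessarily $|g_i|\to\infty$. The next lemma is the small-ball estimate that detects the order of the increments.

\begin{lemma}\label{lem:small}
Let $s\ne s'$ be words in the variables $t_1,\ldots,t_m$, without inverses, and suppose that neither word uses a variable twice. For any bounded open sets $\Omega\subseteq G^m$ and $L\subseteq G$, the Haar measure of
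\[ E_i:=\{t\in\Omega:g_i\,s(t)s'(t)^{-1}g_i^{-1}\in L\} \]
tends to $0$ as $i\to\infty$.
\end{lemma}

\begin{proof}
The map $\Phi(t):=s(t)s'(t)^{-1}$ is analytic, and $\Phi(e,\ldots,e)=e$. We claim that $c$ is a value of $\Phi$. If some variable occurs in only one word, setting the others to $e$ shows that $\Phi$ is onto. Otherwise two variables occur in opposite orders. Setting the others to $e$ leaves $xy(yx)^{-1}=[x,y]$, with $x$ and $y$ arbitrary.

Suppose that the open sets $E_i$ have measure at least $\eps>0$ for infinitely many $i$. By Lemma~\ref{lem:steinhaus} there is an $r$ such that $c\in(\Phi(E_i)\Phi(E_i)^{-1})^r$ for these $i$. Then $g_icg_i^{-1}$ lies in the bounded set $(LL^{-1})^r$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}: necessity of \textup{(B)}]
Suppose first that $G$ is a Lie group. In Section~\ref{sec:gap} take $\sigma=1$, $N_k=k^2$, and $\Pr(\ell\ge k)=k_0/k$ for $k\ge k_0$. Let $\cG$ be the event that, for every $k\ge k_0$, conditions (G1) and (G2) hold and the first two letters of level at least $k$ do not both have level $k$.

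For a given $k$, (G1) fails with probability $(1-k_0/(k+1))^{k^2}\le\exp(-k)$. The last condition fails with probability $\Pr(\ell=k\mid\ell\ge k)^2=(k+1)^{-2}$. Summing over $k$, we get $\Pr(\cG)\ge3/4$ for large $k_0$. On $\cG$, only the first label of a $k$-block has level $k$.

We choose the cells by induction on $k$. The set $K_k$ is determined by the earlier choices. Let $L$ be a bounded open set containing $K_k^{-1}\{x:|x|\le2\}K_k$. Introduce a variable $t_\alpha$ for each $k$-label $\alpha$ other than the spare one. It ranges over the interior of the parent's cell if $\alpha$ has level less than $k$, and over the open unit ball if $\alpha$ has level $k$. The cell of $\alpha$ will be centred at $t_\alpha$ in the first case and at $g_it_\alpha$ in the second.

The product of the centres along a non-empty $s\in\cW_k$ is then $g_is(t)$. Apply Lemma~\ref{lem:small} to the finitely many pairs of words. For large $i$ there is a $t$ such that
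\[ g_is(t)s'(t)^{-1}g_i^{-1}\notin L\quad\text{for all distinct non-empty }s,s'\in\cW_k. \]
Since $|g_i|\to\infty$, we may also assume that $(g_is(t))^{\pm1}\notin L$ for all non-empty $s\in\cW_k$. Fix such $i$ and $t$.

If the cells are replaced by their centres, then (S1) holds, and the distance in (S2) is zero. By continuity and compactness of $K_k$, both conditions hold for a sufficiently small radius $\delta_k\le1/k$. We also take $\delta_k$ small enough that each cell lies in its parent's cell. Proposition~\ref{prop:decode} now gives a non-constant harmonic function.

A general connected $G$ has a compact normal subgroup $K$ such that $G/K$ is a Lie group, by the Gleason--Yamabe theorem \cite{MZ}. The quotient map is proper, so $G/K$ also violates (B). Lift the law just constructed from $G/K$ to $G$, using Haar measure on the cosets of $K$. The lift has full support, and the harmonic function pulls back.
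\end{proof}

\section{Bounded commutators}\label{sec:pos}

Call a bounded function $h$ \emph{regular} if $\sup_x|h(ux)-h(x)|\to0$ as $u\to e$. Any harmonic $h$ is a pointwise limit of regular harmonic functions $x\mapsto\int\varphi(u)h(u^{-1}x)\,\ud u$, with $\varphi$ continuous and compactly supported. So it is enough to consider regular $h$.

For such $h$ on a connected Lie group, the functions $g\mapsto h(gy)$, $y\in G$, are equicontinuous. By martingale convergence, a.s.\ the limit
\[ H(g):=\lim_{n\to\infty}h(gS_n) \]
exists locally uniformly in $g$. Moreover $h(g)=\E H(g)$. We first deal with central tori.

\begin{lemma}\label{lem:torus}
Let $T$ be a central torus in a connected Lie group $G$. If $G/T$ is Choquet--Deny, then so is $G$.
\end{lemma}

\begin{proof}
Let $h$ be regular and harmonic for an adapted law. Its Fourier coefficients along $T$ are also regular and harmonic, and it suffices to show that they are constant. So assume that $h\not\equiv0$ and that $h(zx)=\chi(z)h(x)$ for $z\in T$, where $\chi$ is a character of $T$.

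Fix $a\in G$. The function
\[ F(g):=\E\big[H(ag)\overline{H(g)}\big]=\lim_{n\to\infty}\E\big[h(agS_n)\overline{h(gS_n)}\big] \]
is regular, harmonic and $T$-invariant. Hence it equals a constant $\lambda(a)$. By the Markov property, $F(gS_n)$ is the conditional expectation of $H(ag)\overline{H(g)}$ given $X_1,\ldots,X_n$. Letting $n\to\infty$ gives $H(ag)\overline{H(g)}=\lambda(a)$ a.s.

In particular $|H(g)|^2=\lambda(e)$, which is positive since $h\not\equiv0$. So $\lambda(e)H(ag)=\lambda(a)H(g)$ a.s., and taking expectations gives $\lambda(e)h(ag)=\lambda(a)h(g)$. Thus $\lambda/\lambda(e)$ is multiplicative, and $h$ is invariant under commutators. It descends to an abelian quotient of $G$, so it is constant by \cite{CD}.
\end{proof}

For a connected Lie group $G$, let $N$ be the subgroup generated by the commutators. We give $N$ its own topology as a connected Lie group, and write $\fn$ for its Lie algebra. The map $(x,y)\mapsto[x,y]$ is continuous into $N$. The next lemma is in the spirit of Tits's description of bounded conjugacy classes \cite{Ti}; we include a direct proof.

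\begin{lemma}\label{lem:ad}
Let $G$ be a connected Lie group that satisfies \textup{(B)} and has no non-trivial central torus. Then the closure $\cK$ of $\Ad(G)|_{\fn}$ is a compact group.
\end{lemma}

\begin{proof}
Use a left-invariant Riemannian metric on $G$. The function $\beta(x):=\sup_g|gxg^{-1}|$ is subadditive, symmetric and lower semicontinuous. By (B) it is finite on $N$. By Baire's theorem it is bounded on an open subset of $N$, and hence on a neighbourhood of $e$ in $N$. Choose $r$ and a norm on the Lie algebra so that $\beta(\exp Y)\le r$ whenever $Y\in\fn$ and $\|Y\|\le1$.

Suppose that $\lambda_i:=\|\Ad(g_i)Y_i\|\to\infty$ for some $g_i\in G$ and unit vectors $Y_i\in\fn$. We may assume that $\lambda_i^{-1}\Ad(g_i)Y_i\to Y\ne0$. For every $t\in\R$,
\[ |\exp(tY)|=\lim_{i\to\infty}|g_i\exp(tY_i/\lambda_i)g_i^{-1}|\le r. \]
So $\exp(\R Y)$ is relatively compact, and $\ad Y$ is diagonalizable over $\mathbb{C}$. Its eigenvalues are limits of those of $\lambda_i^{-1}\ad Y_i$, so they vanish. Hence $\ad Y=0$, and the closure of $\exp(\R Y)$ is a non-trivial central torus, which is excluded. Therefore the group $\Ad(G)|_{\fn}$ is bounded.
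\end{proof}

Each $A\in\cK$ determines a continuous automorphism $\alpha_A$ of $N$ with $\alpha_A(\exp Y)=\exp(AY)$. Indeed, if $\Ad(g_j)|_{\fn}\to A$, then writing $x\in N$ as a product of exponentials shows that $g_jxg_j^{-1}$ converges in $N$, and we call the limit $\alpha_A(x)$. The same expression shows that $\alpha_A(x)$ is continuous in $A$.

We finish by exchanging two consecutive increments, a device familiar from the case of step~$2$ (compare \cite{Gu,Ra}).

\begin{proof}[Proof of Theorem~\ref{thm:main}: sufficiency of \textup{(B)}]
Suppose first that $G$ is a Lie group. Condition (B) passes to quotients. By Lemma~\ref{lem:torus} and induction on the dimension, we may assume that Lemma~\ref{lem:ad} applies. Let $h$ be regular and harmonic for an adapted $\mu$. Replacing $\mu$ by $\sum_{j\ge1}2^{-j}\mu^{*j}$, we may assume that $P:=\supp\mu$ is a semigroup.

Let $M$ be the closed subgroup of $N$ generated by $\{[x,y]:x,y\in P\}$. We claim that $M=N$. The identity $x[y,z]x^{-1}=[xy,z][x,z]^{-1}$ shows that $xMx^{-1}\subseteq M$ for $x\in P$. The set $\{A\in\cK:\alpha_A(M)\subseteq M\}$ is a closed subsemigroup of a compact group, hence a subgroup. It contains $\Ad(P)|_{\fn}$, so it equals $\cK$. Thus $M$ is normal in $G$. Elements of $P$ commute modulo $M$, so all commutators of the dense subgroup generated by $P$ lie in $M$. The claim follows by continuity.

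Since $h(gS_n)$ is a bounded martingale,
\[ \sum_n\E\iint|h(gS_nxy)-h(gS_n)|^2\,\mu(\ud x)\mu(\ud y)<\infty. \]
Use this for a countable dense set of $g$, together with equicontinuity. Almost surely, for $\mu\otimes\mu$-almost all $(x,y)$, both $h(gS_nxy)$ and $h(gS_nyx)$ converge to $H(g)$, locally uniformly in $g$.

Fix such an outcome, and a subsequence along which $\Ad(S_n)|_{\fn}$ converges to some $A\in\cK$. We have $S_nxy=(S_n[x,y]S_n^{-1})S_nyx$. Passing to the limit gives
\[ H(g)=H(g\,\alpha_A([x,y]))\quad\text{for all }g\in G. \]
The elements $u\in N$ with $H(g\,\alpha_A(u))=H(g)$ for all $g$ form a closed subgroup of $N$. It contains $[x,y]$ for almost all pairs, hence for all $x,y\in P$, and so it equals $N$. As $\alpha_A$ is onto, $H$ is invariant under $N$. Taking expectations, so is $h$, and $h$ is constant by \cite{CD}.

In a general connected $G$, every neighbourhood of $e$ contains a compact normal subgroup $K$ such that $G/K$ is a Lie group \cite{MZ}. The average $x\mapsto\int_Kh(kx)\,\ud k$ is harmonic on $G/K$, so it is constant. Since $h$ is regular, these averages converge uniformly to $h$ as the neighbourhood shrinks.
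\end{proof}

\section{The critical moment on nilpotent groups}\label{sec:nil}

Now let $G$ be a simply connected nilpotent Lie group of step $\kappa$ and dimension $d$, with $\rho(x,y)=|x-y|$. We use the polynomial estimates (P1)--(P3) of Appendix~\ref{sec:app}. Constants $c,C>0$ depend only on $G$ and the chosen basis.

Part (i) of Theorem~\ref{thm:moment} follows from the entropy method of \cite{Av,De,KV}, applied after smoothing at a scale that shrinks with time.

\begin{proof}[Proof of Theorem~\ref{thm:moment}(i)]
Let $h$ be regular and harmonic, and fix $g\in G$. Put $W_n:=n(2+\max_{i\le n}|X_i|)$. The moment assumption gives $\E\log W_n=o(n)$. So $r_n:=(n\E\log W_n)^{1/2}$ satisfies $r_n\to\infty$, $r_n=o(n)$ and $\Pr(\log W_n\le r_n)\to1$.

Let $U$ be independent of the walk and uniform on $\{x:|x|\le\exp(-(\kappa^2+1)r_n)\}$. By (P1), $\|\Ad(S_k)\|\le CW_n^{\kappa^2}$ for $k\le n$. Hence $S_kUS_k^{-1}\to e$ in probability, uniformly in $k\le n$, and regularity gives
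\begin{equation}\label{eq:smooth}
\max_{k\le n}\E|h(gS_kU)-h(gS_k)|\to0.
\end{equation}

Let $\eta_k$ be the differential entropy of $S_kU$. Its density is bounded, so $\eta_k>-\infty$, and $\eta_0=-O(r_n)$. Gibbs' inequality, with a reference density proportional to $(2+|x|)^{-d-1}$, gives
\[ \eta_k\le C+C\,\E\log(2+|S_kU|)=o(n)\quad\text{for }k\le n. \]
So there is $k=k(n)\in\{1,\ldots,n\}$ with $\eta_k-\eta_{k-1}\le o(1)$. Since Lebesgue measure is left-invariant, $\eta_k-\eta_{k-1}$ is the mutual information of $X_1$ and $S_kU$. Pinsker's inequality yields
\[ \E\big|\E[h(gS_kU)\mid X_1]-\E h(gS_kU)\big|\to0. \]
But $\E[h(gS_k)\mid X_1]=h(gX_1)$, so \eqref{eq:smooth} gives $h(gX_1)=h(g)$ a.s. Thus $h(gx)=h(g)$ for all $g\in G$ and $x\in\supp\mu$, and $h$ is constant.
\end{proof}

For part (ii), let $\kappa\ge3$. We use the construction of Section~\ref{sec:gap} with uniform signs and
\[ \Lambda:=4\kappa(\kappa+4),\qquad R_k:=\exp(\Lambda^k),\qquad\delta_k:=R_k^{-2\kappa-2},\qquad N_k:=\lceil\Lambda^kk^{-3}\rceil. \]
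We take $\Pr(\ell=k)$ proportional to $k^4\Lambda^{-k}$ for $k\ge k_0$. Throughout, $k_0$ is large. In particular $\Pr(\ell=k)\ge k^4\Lambda^{-k}$ and $N_k\le R_{k-1}$ for $k\ge k_0$.

Let $\cG$ be the event that (G1) and (G2) hold for all $k\ge k_0$. For a given $k$, (G1) fails with probability at most $\exp(-N_k\Pr(\ell=k+1))\le\exp(-k/\Lambda)$. Hence $\Pr(\cG)\ge3/4$. A $k$-block may now contain several labels of level $k$.

Suppose that the cells of the $(k-1)$-labels have been chosen inside $\{x:|x|\le2R_{k-1}\}$. We choose the centres $t_\alpha$ for the $k$-labels, other than the spare one, independently at random. If $\alpha$ has level $k$, then $t_\alpha$ is uniform on $\{x:|x|\le R_k\}$. Otherwise it is uniform on the cube of radius $\delta_{k-1}/2$ concentric with the parent's cell. The new cells are then nested as required, and they lie in $\{x:|x|\le2R_k\}$.

\begin{lemma}\label{lem:quant}
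For distinct $s,s'\in\cW_k$, the polynomial map $F(t):=s(t)s'(t)^{-1}$ satisfies
\[ \Pr\big(|F(t)|\le R_{k-1}^{2\kappa+1}\big)\le\exp(-\Lambda^k/(2\kappa)). \]
\end{lemma}

\begin{proof}
Fix a non-central commutator $u=[x_0,y_0]$, and an element $Y$ with $|Y|=1$ that does not commute with $u$. The maps $R\mapsto(RY)u(RY)^{-1}$ and $R\mapsto[RY,u]$ are non-constant polynomials. So both have norm at least $cR$ for large $R$.

We first find a point $t^*$ with $|F(t^*)|\ge cR_k$, such that $|t^*_\alpha|\le R_k$ for labels of level $k$ and $|t^*_\alpha|\le R_{k-1}$ for the others. The \emph{exponent} of a label in a word is its sign, or $0$ if it is absent. Variables not mentioned below are set to $e$. There are three cases.
\begin{itemize}
\item Some label of level $k$ has different exponents in $s$ and $s'$. This includes the case where one word is empty. Setting its variable to $R_kY$ gives $|F|\ge R_k$.
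\item There is no such label, and the words start with different labels. These two labels have level $k$ and occur in opposite orders. So we can make $F=[R_kY,u]$.
\item The words start with the same signed label, followed by words $s_1\ne s_1'$. If some label has different exponents in $s_1$ and $s_1'$, one of the values $\pm u$, $\pm u/2$ for its variable makes $s_1s_1'^{-1}=u$. If not, two labels occur in opposite orders, and values $\pm x_0$, $\pm y_0$ do the same. Setting the first variable to $\pm R_kY$ gives $F=(R_kY)u(R_kY)^{-1}$.
\end{itemize}

The variables occurring in $F$ are uniform on a box $V$ of dimension at most $2dN_k$. The point $t^*$ lies in the dilate of $V$ about its centre by the factor $6R_{k-1}/\delta_{k-1}=6R_{k-1}^{2\kappa+3}$. By (P2), some coordinate of $F$ has supremum on $V$ at least $cR_k(12R_{k-1}^{2\kappa+3})^{-\kappa}$. By (P3), the probability in the lemma is at most
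\[ CN_kR_{k-1}^{2\kappa+3}\big(R_{k-1}^{2\kappa+1}/R_k\big)^{1/\kappa}\le R_{k-1}^{2\kappa+8}R_k^{-1/\kappa}=R_k^{-1/(2\kappa)}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}(ii)]
There are at most $k\prod_{j=k_0}^kb_j\le k\Lambda^{2k^2}$ possible $k$-labels. So the logarithm of the number of pairs of words in $\cW_k$ is $O(N_kk^2)=O(\Lambda^k/k)$. By Lemma~\ref{lem:quant} and a union bound, we can fix the centres so that
\begin{equation}\label{eq:far}
|s(t)s'(t)^{-1}|>R_{k-1}^{2\kappa+1}\quad\text{for all distinct }s,s'\in\cW_k.
\end{equation}

A product $pxx'^{-1}p'^{-1}$ as in (S1) or (S2) has fewer than $4N_k$ factors, each of norm at most $2R_k$. By (P1), moving the factors of $x$ and $x'$ within their cells changes it by at most
\[ 2C(8N_kR_k)^\kappa\delta_k\le R_k^{-1}\le2^{-k}. \]
This proves (S2). If (S1) failed, then moving to the centres would give $s(t)s'(t)^{-1}=p^{-1}yp'$ with $|y|\le3$. By (P1) the norm of this element is at most $C(4N_kR_{k-1})^\kappa\le R_{k-1}^{2\kappa+1}$, contrary to \eqref{eq:far}.

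Thus Proposition~\ref{prop:decode} applies. The law $\mu$ is symmetric and has full support. Finally $\log(1+|X|)\le2\Lambda^\ell$, and $\sum_kk^4\Lambda^{-k}\Lambda^{\gamma k}<\infty$ for all $\gamma<1$.
\end{proof}

\appendix
\section{Analytic and polynomial maps}\label{sec:app}

Lemma~\ref{lem:small} used the following uniform statement of Steinhaus type.

\begin{lemma}\label{lem:steinhaus}
Let $G$ be a connected Lie group and let $\Phi:G^m\to G$ be analytic, with $\Phi(e,\ldots,e)=e$. Let $c\in\Phi(G^m)$, let $\Omega\subseteq G^m$ be open and relatively compact, and let $\eps>0$. There is an integer $r$ such that $c\in(\Phi(E)\Phi(E)^{-1})^r$ for every open $E\subseteq\Omega$ of Haar measure at least $\eps$.
\end{lemma}

\begin{proof}
We may assume that $c\ne e$. The subgroup $J$ generated by $\Phi(G^m)$ is path-connected, so it is a connected Lie subgroup \cite{Ya}. We give $J$ its Lie group topology and a left Haar measure $\nu$. The maps
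\[ \theta_j(t_1,t_1',\ldots,t_j,t_j'):=\Phi(t_1)\Phi(t_1')^{-1}\cdots\Phi(t_j)\Phi(t_j')^{-1} \]
are analytic into $J$, and their images cover $J$. By Sard's theorem, some $\theta_j$ is a submersion at some point. By analyticity its critical set $Z$ is closed and null. Hence the image under $\theta_j$ of Haar measure on $\Omega^{2j}$ is a finite measure that is absolutely continuous with respect to $\nu$.

The set $A:=\theta_j(E^{2j}\setminus Z)$ is open in $J$ and has mass at least $\eps^{2j}$ for this image measure. So $\nu(A)\ge\eps'$, where $\eps'>0$ does not depend on $E$. Also $A$ lies in the compact subset $D:=\theta_j(\overline\Omega^{2j})$ of $J$.

Fix a path $\Gamma$ from $e$ to $c$ in $J$. Take a maximal family $x_1,\ldots,x_q\in\Gamma$ for which the sets $x_iA$ are disjoint. Then $q\le\nu(\Gamma D)/\eps'$, and the open sets $x_iAA^{-1}$ cover $\Gamma$. Since $\Gamma$ is connected, $e$ and $c$ are joined by a chain of at most $q$ of these sets in which consecutive members meet. Two points $y,y'$ in one such set satisfy $y^{-1}y'\in(AA^{-1})^2$. Therefore
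\[ c\in(AA^{-1})^{2q}\subseteq(\Phi(E)\Phi(E)^{-1})^{4jq}. \]
The exponent is bounded independently of $E$, and $e\in\Phi(E)\Phi(E)^{-1}$, so the result follows.
\end{proof}

Section~\ref{sec:nil} uses three standard facts. The first follows from the Baker--Campbell--Hausdorff formula, the second from Chebyshev's extremal inequality on lines through the centre, and the third is the Remez inequality of Brudnyi and Ganzburg \cite{BG}.
\begin{description}
\item[(P1)] In a simply connected nilpotent Lie group of step $\kappa$, the product $x_1\cdots x_n$ is a polynomial of degree at most $\kappa$ in the factors. If all $|x_i|,|x_i'|\le R$, where $R\ge1$, then
\[ |x_1\cdots x_n|\le C(nR)^\kappa,\qquad|x_1\cdots x_n-x_1'\cdots x_n'|\le C(nR)^\kappa\max_i|x_i-x_i'|. \]
\item[(P2)] Let $f$ be a real polynomial of degree at most $\kappa$, let $V\subseteq\R^n$ be a box, and let $V'$ be its dilate about its centre by a factor $\lambda\ge1$. Then $\sup_{V'}|f|\le(2\lambda)^\kappa\sup_V|f|$.
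\item[(P3)] For such $f$ and $V$, and any measurable $E\subseteq V$ of positive volume,
\[ \sup_V|f|\le\Big(\frac{4n\operatorname{vol}V}{\operatorname{vol}E}\Big)^{\kappa}\sup_E|f|. \]
\end{description}

\end{document}
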